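# Optimal Tomography in the Quantum Wasserstein Distance: Attaining the Quantum Hamming Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Learning a state of $n$ qudits of dimension $q$ in trace distance takes on the order of $d^2$ copies, where $d=q^n$. When they introduced the quantum Wasserstein distance of order 1, De Palma, Marvian, Trevisan and Lloyd proposed that this weaker loss could make state estimation much cheaper. We determine how much cheaper, with no assumption on the state. For every sample size $d\le N\le d^2$, the minimax risk equals, up to an additive $O(\log n)$, the radius of a quantum Hamming ball of volume $d^2/N$. For qubits, error $\varepsilon n$ therefore takes $2^{n\{2-h_2(\varepsilon)-\varepsilon\log_23\}}$ copies, up to a factor polynomial in $n$. Here $h_2$ is the binary entropy, and $\varepsilon$ is any accuracy below the hashing threshold $0.189\ldots$. Over the same range we determine the sample complexity at every rank. Pure states gain at most a polynomial factor from the weaker loss. For general states, measuring the copies one at a time is exponentially suboptimal. Our estimator combines a Gaussian sketch of a smoothing channel, one collective measurement and a nuclear norm program.

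## 1 Introduction

Quantum state tomography produces a classical description of an unknown state from measurements on independent copies. Its accuracy is usually measured in trace distance, which is a severe loss for many-body systems: an error on a single site can make two states orthogonal. Often one only needs extensive quantities, such as energies and magnetizations, up to a small error per site. The quantum Wasserstein distance of order 1 (De Palma et al., 2021) captures this requirement. It reduces to the Hamming distance on basis states, and it controls the expectations of all Lipschitz observables.

Formally, consider $n\ge2$ qudits of dimension $q\ge2$, and put $d=q^n$. Let $\mathbb H$ be the space of Hermitian operators on $(\mathbb C^q)^{\otimes n}$, with the trace inner product. We write $\|\cdot\|_1$, $\|\cdot\|_F$ and $\|\cdot\|$ for the nuclear, Frobenius and operator norms. The Wasserstein norm of a traceless $X\in\mathbb H$ is a minimal sum of nuclear norms,

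$$
\|X\|_{W_1}=\frac12\min\Big\{\sum_{\ell=1}^n\|X_\ell\|_1:\ X=\sum_{\ell=1}^nX_\ell,\ X_\ell\in\mathbb H,\ \operatorname{tr}_\ell X_\ell=0\Big\}, \tag{1}
$$

where $\operatorname{tr}_\ell$ traces out qudit $\ell$. Let $\mathcal S_r$ be the set of states of rank at most $r$. We study the minimax risk

$$
R(N,r)=\inf_{\widehat\rho}\ \sup_{\rho\in\mathcal S_r}\mathbb E\|\widehat\rho-\rho\|_{W_1},\qquad R(N)=R(N,d).
$$

The infimum runs over all measurements of $\rho^{\otimes N}$ with outcomes in $\mathcal S_d$.

In trace distance the problem is well understood. At constant accuracy, about $rd$ copies are necessary and sufficient (Haah et al., 2017; O'Donnell and Wright, 2016). Keskin et al. (2026) and Nayak and Zhou (2026) treat measurements that act on few copies at a time.

For the loss (1), De Palma et al. (2021, Section X) listed state estimation as a direction for future work and suggested that far fewer copies could suffice. Rouzé and Stilck França (2024) confirmed this for Gibbs states satisfying a transportation inequality. De Palma et al. (2024) treated arbitrary states, but in a weaker, local distance. Grootveld et al. (2026) compared two standard protocols in the distance (1) at the maximally mixed state.

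These results restrict the state, weaken the loss, or concern particular protocols. None of them determines how many copies are needed to learn an arbitrary state to error $\varepsilon n$ in (1). To our knowledge, even the exponential growth rate of this number was unknown.

In this paper, we find $R(N)$ up to an additive $O(\log n)$ for all $N\ge d$. This gives the sample complexity, at every rank and up to polynomial factors, for every accuracy below the hashing threshold of Bennett et al. (1996). The exponent we obtain is the entanglement-assisted capacity of the depolarizing channel. At low noise, that capacity also governs the number of distinguishable outputs of the channel, by work of Hayden and Winter (2012) and Singh (2026b) on identification codes. Our sketch rests on the Gaussian width of the set of outputs of a channel, a quantity that Singh (2026a) used to bound the size of such codes.

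Section 2 defines the estimator, and Section 3 describes its measurement and computation. Section 4 states the upper and lower bounds and their consequences. Section 5 discusses what remains open. All proofs are in Appendix A. Throughout, $\log$ is the natural logarithm, and $c,C$ denote positive absolute constants.

## 2 Tomography by Smoothing and Sketching

### 2.1 The Smoothing Channel

We use two properties of (1) from De Palma et al. (2021, Section IV). The norm is invariant under conjugation by single-qudit unitaries, and

$$
\|X\|_{W_1}\le \frac n2\|X\|_1. \tag{2}
$$

Let $T_a$, $a\in(\mathbb Z_q^2)^n$, be the Weyl operators. They are tensor products of single-qudit unitaries, and for qubits they are the Pauli strings. The adjoint $T_a^*$ is a phase times $T_{-a}$, and

$$
\operatorname{tr}(T_a^*T_{a'})=d\,\mathbf 1\{a=a'\},\qquad \frac1{d^2}\sum_aT_aXT_a^*=\operatorname{tr}(X)\frac Id. \tag{3}
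$$

Let $|a|$ be the number of sites at which $a$ is nonzero. For an integer $0\le t\le n$, define the volume of the quantum Hamming ball and the corresponding *smoothing channel* by

$$
V_t=\sum_{j=0}^t\binom nj(q^2-1)^j,\qquad \Lambda_t(X)=\frac1{V_t}\sum_{|a|\le t}T_aXT_a^*.
$$

The map $\Lambda_t$ is self-adjoint on $\mathbb H$ and does not increase the nuclear norm.

A unitary on qudit $\ell$ changes a state by an operator with zero partial trace over $\ell$ and nuclear norm at most 2. By (1), it moves the state by at most 1. The triangle inequality and convexity then give, for every state $\rho$,

$$
\|\Lambda_t(\rho)-\rho\|_{W_1}\le t. \tag{4}
$$

A heuristic parameter count indicates what to expect. Smoothing can multiply the rank by $V_t$, so a generic state of rank well above $d/V_t$ should be smoothed to nearly $I/d$. States of smaller rank survive, and they have about $d^2/V_t$ parameters. Section 4 shows that this count gives the true sample complexity when $V_t\le d$.

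### 2.2 Proposed Estimator

For a subspace $\mathcal E\subset\mathbb H$, define the seminorm

$$
\|X\|_{\mathcal E}=\max\{\operatorname{tr}(OX):O\in\mathcal E,\ \|O\|\le1\}=\min\{\|X'\|_1:X-X'\perp\mathcal E\}. \tag{5}
$$

The two expressions agree by the Hahn–Banach theorem. Given $N$ and $t$, we take

$$
\mathcal E=\operatorname{span}\{\Lambda_t(G_1),\ldots,\Lambda_t(G_{k_0})\},\qquad k_0=\Big\lceil d\sqrt{N/V_t}\,\Big\rceil, \tag{6}
$$

where the $G_j$ are independent standard Gaussian vectors in $\mathbb H$. We fix a realization that satisfies Lemma A.1.

The measurement in Section 3 returns a matrix $Y\in\mathcal E$. Our estimator is

$$
\widehat\rho=\Lambda_t(\widetilde\rho),\qquad \widetilde\rho\in\arg\min_{\sigma\in\mathcal S_d}\|Y-\sigma\|_{\mathcal E}, \tag{7}
$$

with ties broken by least Frobenius norm. The radius $t$ is the only tuning parameter.

## 3 Measurement and Computation

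### 3.1 Measuring a Subspace of Observables

The observables in $\mathcal E$ need not commute. We measure them jointly by coupling all the copies weakly to a pointer, following the scheme of Arthurs and Kelly (1965). We choose a pointer wave function that is adapted to the operator norm.

Let $\mathcal E$ be any subspace of dimension $k\ge1$, and put $s=\sqrt{k/(2N)}$. For $A,\Xi\in\mathcal E$, define

$$
\varphi(A)=\gamma\,\{\operatorname{tr}\cosh(A/s)\}^{-k},\qquad 
K(\Xi)=(2\pi)^{-k/2}\int_{\mathcal E}e^{-\mathrm i\operatorname{tr}(\Xi A)}\varphi(A)\,(e^{\mathrm iA})^{\otimes N}\,\mathrm dA, \tag{8}
$$

where $\gamma>0$ is chosen so that $\int\varphi^2=1$. Since $e^{\mathrm iA}$ is unitary, Plancherel's theorem gives $\int K(\Xi)^*K(\Xi)\,\mathrm d\Xi=I$. Thus $K(\Xi)^*K(\Xi)\,\mathrm d\Xi$ is a measurement. We apply it to $\rho^{\otimes N}$ and set $Y=\Xi/N$.

### 3.2 Reconstruction

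By (5), the state $\widetilde\rho$ solves the convex problem

$$
\min_{\sigma,\,X'}\ \|X'\|_1\qquad\text{s.t.}\quad \sigma\succeq0,\quad\operatorname{tr}\sigma=1,\quad Y-\sigma-X'\perp\mathcal E.
$$

This is a semidefinite program of size polynomial in $d$. We make no claim about the circuit complexity of (8).

## 4 Theoretical Analysis

We first bound the error of the measurement, then the risk of the estimator, and then the risk of any procedure from below.

**Theorem 4.1.** *For every subspace $\mathcal E\subset\mathbb H$ of dimension $k\ge1$, every $N\ge1$ and every state $\rho$, the measurement (8) satisfies*

$$
\mathbb E\exp\Big\{\sqrt{kN/2}\;\|Y-\rho\|_{\mathcal E}\Big\}\le(32d)^{2k}.
$$

*In particular, $\mathbb E\|Y-\rho\|_{\mathcal E}\le\log(32d)\sqrt{8k/N}$.*

Hence $O(k\log^2d/\eta^2)$ copies estimate every observable in the unit ball of $\mathcal E$ to accuracy $\eta$. This is an instance of shadow tomography; see Grewal et al. (2026) for recent progress on that problem. Applying the protocol of Chen et al. (2026) to a net of the ball gives $O(k\sqrt{\log d}/\eta^3)$ copies, which could replace Theorem 4.1 with different polynomial factors below. The direct proof keeps our argument self-contained.

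**Theorem 4.2.** *For every $N\ge1$, every $0\le t\le n$ and every state $\rho$, the estimator (7) satisfies*

$$
\mathbb E\|\widehat\rho-\rho\|_{W_1}\le t+Cn\log d\,\Big(\frac{d^2}{NV_t}\Big)^{1/4}.
$$

The first term is the bias from smoothing. The second accounts for sketching and sampling. It drops below 1 once $N$ exceeds $d^2/V_t$ by a polynomial factor. The next result shows that the first term cannot be improved, even in its leading constant.

We call a protocol *single-copy* if it measures the copies one at a time. Each of its measurements has finitely many outcomes and may depend on the earlier outcomes.

**Theorem 4.3.** *Let $r\ge1$ and $0\le t\le n$ be integers with $rV_t\le d$.*

*(a) If $1\le N\le c\,rd/(n^2\log d)$, then $R(N,r)\ge t-4$.*

*(b) If $1\le N\le c\,r^2d/n^3$, then every single-copy protocol has worst-case risk at least $t-4$ over $\mathcal S_r$.*

Theorems 4.2 and 4.3 give our main result.

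**Theorem 4.4.** *For $d\le N\le d^2$, let $t_N=\max\{t:NV_t\le d^2\}$. Then*

$$
|R(N)-t_N|\le C\Big(1+\frac{\log n}{\log q}\Big).
$$

By monotonicity of $R$, the same bound holds for $N>d^2$ with $t_N=0$. To express the result as a sample complexity, put

$$
H(\varepsilon)=-\varepsilon\log\varepsilon-(1-\varepsilon)\log(1-\varepsilon)+\varepsilon\log(q^2-1).
$$

The hashing threshold $\varepsilon_q$ is the solution of $H(\varepsilon)=\log q$ in $(0,1/2)$. For qubits, $\varepsilon_2=0.189\ldots$.

**Corollary.** *Fix $q$ and $0<\varepsilon<\varepsilon_q$. Let $N^*(\varepsilon,r)$ be the least $N\ge1$ with $R(N,r)\le\varepsilon n$, and let $r_\varepsilon=\min\{r,\,de^{-nH(\varepsilon)}\}$. For all sufficiently large $n$ and all $1\le r\le d$,*

$$
n^{-C}\,d\,r_\varepsilon\le N^*(\varepsilon,r)\le n^{C}\,d\,r_\varepsilon.
$$

*Single-copy protocols need at least $n^{-C}d\,r_\varepsilon^2$ copies.*

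The Wasserstein loss thus acts as a cap on the rank at $de^{-nH(\varepsilon)}$. Three cases illustrate this.

**Case 1:** *arbitrary states.* The sample complexity is $d^2e^{-nH(\varepsilon)}$ up to polynomial factors. For qubits and $\varepsilon=0.1$ this is about $2^{1.37n}$, compared with $2^{2n}$ in trace distance.

**Case 2:** *pure states.* The sample complexity remains $d$ up to polynomial factors. Theorem 4.3 with $t=\lfloor\varepsilon_qn\rfloor$ shows that the risk is at least $\varepsilon_qn-5$ while $N\le cd/(n^2\log d)$. By (2) and trace distance tomography, it is at most 1 once $N\ge Cn^2d$.

**Case 3:** *single-copy protocols.* For arbitrary states these need at least $d^3e^{-2nH(\varepsilon)}$ copies up to polynomial factors. For qubits and $\varepsilon=0.1$ this exceeds $2^{1.74n}$. Collective measurements therefore give an exponential advantage for every $\varepsilon<\varepsilon_q$.

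## 5 Discussion

Measuring error in the Wasserstein distance saves an exponential factor in tomography of general states. Up to polynomial terms, this factor is the number of Weyl errors within the tolerated radius. States whose rank is below the resulting cap gain at most a polynomial factor.

Several questions remain. We do not determine the risk for $N<d$, which corresponds to accuracies beyond the hashing threshold. Theorem 4.2 still holds there, but the condition $rV_t\le d$ in Theorem 4.3 can no longer be met at the relevant radius. For single-copy protocols we prove only a lower bound. It would also be of interest to find the exact polynomial factors in the corollary.

## Appendix A: Details of the Proofs

### A.1 On the Gaussian Sketch

We use two standard results.

- The $M^*$ bound of Milman and of Pajor and Tomczak-Jaegermann (Vershynin, 2018, Theorem 9.4.2). Let $\mathcal K$ be a bounded subset of a Euclidean space, and let $G,G_1,\ldots,G_{k_0}$ be independent standard Gaussian vectors. Then
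$$
\mathbb E\operatorname{diam}\big(\mathcal K\cap\{G_1,\ldots,G_{k_0}\}^\perp\big)\le \frac C{\sqrt{k_0}}\,\mathbb E\sup_{x\in\mathcal K}\langle G,x\rangle.
$$
- The bound for matrix Gaussian series (Tropp, 2015, Theorem 4.1.1). For $A_\alpha\in\mathbb H$ and independent standard normal $g_\alpha$,
$$
\mathbb E\Big\|\sum_\alpha g_\alpha A_\alpha\Big\|\le\Big\{2\log(2d)\Big\|\sum_\alpha A_\alpha^2\Big\|\Big\}^{1/2}.
$$

**Lemma A.1.** *With probability at least $1/2$, the subspace (6) is nonzero and satisfies*

$$
\|\Lambda_t(X)\|_1\le\|X\|_{\mathcal E}+2\delta\|X\|_1\quad\text{for all }X\in\mathbb H,\qquad\text{where }\ \delta=Cd\sqrt{\frac{\log(2d)}{k_0V_t}}.
$$

*Proof.* The subspace is nonzero almost surely, because $\Lambda_t$ preserves the trace. Let $(F_\alpha)$ be an orthonormal basis of $\mathbb H$. Then $\sum_\alpha F_\alpha AF_\alpha=\operatorname{tr}(A)I$ for every matrix $A$. By (3),

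$$
\sum_\alpha\Lambda_t(F_\alpha)^2=\frac1{V_t^2}\sum_{|a|,|a'|\le t}\operatorname{tr}(T_a^*T_{a'})\,T_aT_{a'}^*=\frac d{V_t}I.
$$

Let $\mathcal K=\{\Lambda_t(X):X\in\mathbb H,\ \|X\|_1\le1\}$. By the duality of the nuclear and operator norms,

$$
\mathbb E\sup_{x\in\mathcal K}\langle G,x\rangle=\mathbb E\|\Lambda_t(G)\|\le\sqrt{2d\log(2d)/V_t}.
$$

Since $\Lambda_t$ is self-adjoint, $X\perp\mathcal E$ implies $\Lambda_t(X)\perp G_j$ for all $j$. The $M^*$ bound and Markov's inequality then show that, with probability at least $1/2$,

$$
\|\Lambda_t(X)\|_1\le\sqrt d\,\|\Lambda_t(X)\|_F\le\delta\|X\|_1\qquad\text{for all }X\perp\mathcal E.
$$

For general $X$, use (5) to choose $X'$ with $X-X'\perp\mathcal E$ and $\|X'\|_1=\|X\|_{\mathcal E}\le\|X\|_1$. Then

$$
\|\Lambda_t(X)\|_1\le\|X'\|_1+\delta\|X-X'\|_1\le\|X\|_{\mathcal E}+2\delta\|X\|_1.\qquad\square
$$

### A.2 Proof of Theorem 4.1

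We begin with two matrix inequalities.

**Lemma A.2.** *Let $A,B\in\mathbb H$ and let $\rho$ be a state. Then*

$$
\operatorname{Re}\operatorname{tr}\cosh(A+\mathrm iB)\ge(2-\cosh\|B\|)\operatorname{tr}\cosh A, \tag{9}
$$

$$
\log\|e^{\mathrm iA+B}\rho^{1/2}\|_F^2\le2\operatorname{tr}(\rho B)+2\|A\|\|B\|+2\|B\|^2. \tag{10}
$$

*Proof.* Write $\operatorname{tr}e^{A+zB}=\sum_{m\ge0}a_mz^m$. The coefficients are real, since the function is real for real $z$. By the Dyson expansion, $a_m$ is the integral of

$$
\operatorname{tr}\big(e^{u_0A}Be^{u_1A}\cdots Be^{u_mA}\big)
$$

over the simplex $\{u_j\ge0,\ \sum_j u_j=1\}$, with a measure of total mass $1/m!$. Hölder's inequality for Schatten norms gives $|a_m|\le\|B\|^m\operatorname{tr}(e^A)/m!$. Therefore

$$
\operatorname{Re}\operatorname{tr}e^{A+\mathrm iB}=\sum_{m\ge0}(-1)^ma_{2m}\ge(2-\cosh\|B\|)\operatorname{tr}e^A.
$$

Adding the same inequality for $(-A,-B)$ proves (9).

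For (10), let $f(u)$ be the logarithm of the trace of $e^{u(\mathrm iA+B)}\rho\,e^{u(-\mathrm iA+B)}$. Let $\rho_u$ be this matrix divided by its trace. Differentiation gives $f'(u)=2\operatorname{tr}(B\rho_u)$ and

$$
f''(u)=2\mathrm i\operatorname{tr}([B,A]\rho_u)+4\operatorname{tr}(B^2\rho_u)-4\{\operatorname{tr}(B\rho_u)\}^2\le4\|A\|\|B\|+4\|B\|^2.
$$

Since $f(0)=0$, Taylor's formula for $f(1)$ gives (10). $\square$

*Proof of Theorem 4.1.* Define the matrix-valued function

$$
\Psi(A)=\varphi(A)\,(e^{\mathrm iA}\rho^{1/2})^{\otimes N}.
$$

Its Fourier transform is $\widehat\Psi(\Xi)=K(\Xi)(\rho^{1/2})^{\otimes N}$. Hence the outcome $\Xi$ has density $\|\widehat\Psi(\Xi)\|_F^2$. We will use

$$
\tfrac12e^{\|A\|/s}\le\operatorname{tr}\cosh(A/s)\le d\,e^{\|A\|/s}. \tag{11}
$$

Fix $B\in\mathcal E$ with $\|B\|=s$. Since $2-\cosh1>1/3$, inequality (9) shows that $z\mapsto\Psi(A+zB)$ is holomorphic on a neighborhood of the strip $|\operatorname{Im}z|\le1$. It also gives $|\varphi(A-\mathrm iuB)|\le3^k\varphi(A)$ for $u\in[-1,1]$. We have $2Ns^2=k$ and $2Ns=k/s$, so (10) yields

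$$
\|\Psi(A-\mathrm iuB)\|_F^2\le9^k\varphi(A)^2\exp\{2Nu\operatorname{tr}(\rho B)+k\|A\|/s+k\}. \tag{12}
$$

By (11), the right side is at most a constant multiple of $e^{-k\|A\|/s}$, uniformly in $u\in[-1,1]$. We may therefore apply Cauchy's theorem on each line parallel to $B$. It shows that the Fourier transform of $A\mapsto\Psi(A-\mathrm iB)$ is $e^{\operatorname{tr}(\Xi B)}\widehat\Psi(\Xi)$. By Plancherel's theorem and (12),

$$
\mathbb E\,e^{2\operatorname{tr}(\Xi B)}=\int\|\Psi(A-\mathrm iB)\|_F^2\,\mathrm dA\le(9e)^ke^{2N\operatorname{tr}(\rho B)}\int\varphi(A)^2e^{k\|A\|/s}\,\mathrm dA.
$$

By (11) and the normalization of $\varphi$,

$$
\int\varphi(A)^2e^{k\|A\|/s}\,\mathrm dA\le(2d)^{2k}\,\frac{\int e^{-k\|A\|/s}\,\mathrm dA}{\int e^{-2k\|A\|/s}\,\mathrm dA}=(2d)^{2k}\,2^k.
$$

The last equality follows by rescaling $A$ in the $k$-dimensional space $\mathcal E$. Writing $B=sO$, we have shown that

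$$
\mathbb E\exp[2Ns\operatorname{tr}\{O(Y-\rho)\}]\le(72e\,d^2)^k\qquad\text{for all }O\in\mathcal E\text{ with }\|O\|=1.
$$

The unit sphere of $(\mathcal E,\|\cdot\|)$ has a $1/2$-net $\mathcal O$ of size at most $5^k$, and $\|X\|_{\mathcal E}\le2\max_{O\in\mathcal O}\operatorname{tr}(OX)$ for every $X$. Summing over the net gives

$$
\mathbb E\exp\{Ns\|Y-\rho\|_{\mathcal E}\}\le(360e\,d^2)^k\le(32d)^{2k}.
$$

Since $Ns=\sqrt{kN/2}$, this is the first claim. The second follows from Jensen's inequality. $\square$

### A.3 Proof of Theorem 4.2

Let $\Delta=\widetilde\rho-\rho$, so that $\|\Delta\|_1\le2$. Since $\rho$ is feasible in (7), we have $\|\Delta\|_{\mathcal E}\le2\|Y-\rho\|_{\mathcal E}$. Combining (2), (4) and Lemma A.1,

$$
\|\widehat\rho-\rho\|_{W_1}\le t+\frac n2\|\Lambda_t(\Delta)\|_1\le t+n\|Y-\rho\|_{\mathcal E}+2n\delta.
$$

Since $\dim\mathcal E\le k_0$, Theorem 4.1 gives

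$$
\mathbb E\|\widehat\rho-\rho\|_{W_1}\le t+Cn\log d\,\Big(\sqrt{\frac{k_0}N}+\frac d{\sqrt{k_0V_t}}\Big).
$$

Because $V_t\le d^2$, the choice in (6) satisfies $d\sqrt{N/V_t}\le k_0\le2d\sqrt{N/V_t}$. Each term in the parentheses is then at most $\sqrt2\,\{d^2/(NV_t)\}^{1/4}$. $\square$

### A.4 Proof of Theorem 4.3

We first record two facts about volumes. With $b=(q^2-1)/2\ge3/2$,

$$
V_t\ge q^{2t},\qquad\qquad V_j\ge bV_{j-1}\quad\text{for }1\le j\le2n/3. \tag{13}
$$

The first holds by counting the errors supported on $t$ fixed sites. For the second, the ratio of the summands of index $i$ and $i-1$ in $V_j$ is $(n-i+1)(q^2-1)/i$, which is at least $b$ for $i\le2n/3$. In particular, $V_t\le d$ implies $t\le n/2$.

The next lemma uses the Hamming neighborhoods of a subspace and the associated distance observable (Osborne and Winter, 2009; Eldar and Harrow, 2017). It is a rank version of the entropy continuity bound of De Palma and Trevisan (2023).

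**Lemma A.3.** *If $\rho\in\mathcal S_r$ and $rV_t\le d$, then $\|\rho-I/d\|_{W_1}\ge t-2$.*

*Proof.* Let $P_j$ be the projector onto the span of the spaces $T_a\operatorname{range}(\rho)$ with $|a|\le j$. Then $\operatorname{tr}P_j\le rV_j$. Put $D=\sum_{j=0}^{t-1}(I-P_j)$, so that $\operatorname{tr}(D\rho)=0$.

Fix a site $\ell$. Let $Q_j$ project onto the span of the images of $\operatorname{range}(P_j)$ under all operators on qudit $\ell$. Then $P_j\preceq Q_j\preceq P_{j+1}$. Moreover, $Q_j$ commutes with every operator on qudit $\ell$, so it acts as the identity on that qudit. The same is true of $D_\ell=\sum_{j<t}(I-Q_j)$, and

$$
0\preceq D-D_\ell\preceq\sum_{j<t}(P_{j+1}-P_j)\preceq I.
$$

Whenever $\operatorname{tr}_\ell X_\ell=0$, it follows that

$$
\operatorname{tr}(DX_\ell)=\operatorname{tr}\{(D-D_\ell-I/2)X_\ell\}\le\tfrac12\|X_\ell\|_1.
$$

By (1), $\operatorname{tr}(DX)\le\|X\|_{W_1}$ for every traceless $X\in\mathbb H$. Taking $X=I/d-\rho$ and using (13),

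$$
\|\rho-I/d\|_{W_1}\ge t-\frac rd\sum_{j<t}V_j\ge t-\frac{rV_t}{d(b-1)}\ge t-2.\qquad\square
$$

Let $U$ be Haar distributed on the unitary group of dimension $d$, equipped with the Frobenius metric. We use two results of Meckes and Meckes (2013). Every $L$-Lipschitz function $f$ satisfies

$$
\operatorname{Ent}(f^2)\le\frac Cd\,\mathbb E\|\nabla f\|_F^2,\qquad \mathbb P\{f(U)\le\mathbb Ef-u\}\le e^{-c_1du^2/L^2}\quad(u>0). \tag{14}
$$

Here $\operatorname{Ent}(g)=\mathbb E(g\log g)-\mathbb Eg\log\mathbb Eg$, and $c_1>0$ is an absolute constant.

Fix a projector $\Pi$ of rank $r$. Our prior is the random state $\rho_U=U\Pi U^*/r$. Randomly rotated projectors also underlie the trace distance lower bounds of Haah et al. (2017).

**Lemma A.4.** *If $rV_t\le d$, then every fixed state $\sigma$ satisfies*

$$
\mathbb P\{\|\rho_U-\sigma\|_{W_1}\le t-3\}\le\beta,\qquad\text{where }\beta=e^{-c_1rd/n^2}.
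$$

*Proof.* Put $f(U)=\|\rho_U-\sigma\|_{W_1}$. Both the norm and the law of $\rho_U$ are invariant under conjugation by $T_a$. Hence $\mathbb Ef=\mathbb E\|\rho_U-T_a\sigma T_a^*\|_{W_1}$ for every $a$. Averaging over $a$, and using convexity, (3) and Lemma A.3, we obtain

$$
\mathbb Ef\ge\mathbb E\|\rho_U-I/d\|_{W_1}\ge t-2.
$$

Next, $r(\rho_U-\rho_{U'})=(U-U')\Pi U^*+U'\Pi(U-U')^*$. Each term on the right has nuclear norm at most $\sqrt r\,\|U-U'\|_F$. By (2), $f$ is $(n/\sqrt r)$-Lipschitz. The claim follows from (14) with $u=1$. $\square$

*Proof of Theorem 4.3.* We may assume $t>4$. Draw the unknown state from the prior, and for a given estimator put

$$
\pi=\mathbb P\{\|\widehat\rho-\rho_U\|_{W_1}\le t-3\}.
$$

It suffices to show that $\pi\le1/n$. The average risk is then at least $(t-3)(1-1/n)\ge t-4$.

(a) Let $M(\mathrm d\sigma)$ be the measurement that defines the estimator. Since $\rho_U^{\otimes N}\preceq I$, the law of the outcome is dominated by the measure $\operatorname{tr}M(\mathrm d\sigma)$. This measure does not depend on $U$ and has total mass $d^N$. By Fubini's theorem and Lemma A.4,

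$$
\pi\le\int\mathbb P\{\|\sigma-\rho_U\|_{W_1}\le t-3\}\operatorname{tr}M(\mathrm d\sigma)\le\beta d^N.
$$

If $N\log d\le c_1rd/(2n^2)$, then $\pi\le d^{-N}\le1/n$.

(b) We bound mutual information by Fisher information through the logarithmic Sobolev inequality. This method appears in Aras et al. (2019) and was applied to tomography by Keskin et al. (2026). The Fisher information bound is of the type proved by Gill and Massar (2000).

Condition on any internal randomness of the protocol. The sequence of outcomes $Z$ then has probabilities

$$
p_z(U)=\prod_{j=1}^N\operatorname{tr}(M_{z_1\ldots z_j}\rho_U),\qquad M_{z_1\ldots z_j}\succeq0,\quad\sum_{z_j}M_{z_1\ldots z_j}=I.
$$

After zero operators are discarded, every factor is positive for almost all $U$. Each $\sqrt{p_z}$ is Lipschitz, being a product of terms $\|M^{1/2}U\Pi\|_F/\sqrt r$. By (14), the mutual information satisfies

$$
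\mathcal I(U;Z)=\sum_z\operatorname{Ent}(p_z)\le\frac Cd\,\mathbb E\|\nabla\log p_Z(U)\|_F^2.
$$

For fixed $U$, the score $\nabla\log p_Z(U)$ is a sum of $N$ martingale differences, since the conditional probabilities at each step sum to one. For $M\succeq0$, the identity $\rho_U^2=\rho_U/r$ gives

$$
\|\nabla\operatorname{tr}(M\rho_U)\|_F^2=\|[M,\rho_U]\|_F^2\le\frac4r\operatorname{tr}(M^2\rho_U)\le\frac4r\operatorname{tr}(M)\operatorname{tr}(M\rho_U).
$$

Dividing by $\operatorname{tr}(M\rho_U)$ and summing over the outcomes of one step, we see that each difference has conditional second moment at most $4d/r$. Hence $\mathcal I(U;Z)\le CN/r$.

If $U$ and $Z$ were independent, the event defining $\pi$ would have probability at most $\beta$, by Lemma A.4. The data processing inequality therefore gives $\mathcal I(U;Z)\ge\pi\log(1/\beta)-\log2$. Thus

$$
\pi\le\frac{n^2}{c_1rd}\Big(\frac{CN}r+\log2\Big).
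$$

If $N\le cr^2d/n^3$ with $c$ small, the first term contributes at most $1/(2n)$. The same hypothesis forces $d^3\ge1/c$. Since $n\le\log_2d$, the second term also contributes at most $1/(2n)$ when $c$ is small. $\square$

### A.5 Proof of Theorem 4.4 and the Corollary

*Proof of Theorem 4.4.* Let $c\le1$ be the constant in Theorem 4.3. Let $m$ be the least positive integer with

$$
b^m\ge\max\{(n\log d)^4,\ 2n^2\log d/c\}.
$$

Since $b\ge\sqrt q$ and $\log d=n\log q$, we have $m\le C(1+\log n/\log q)$. Since $N\ge d$, we have $V_{t_N}\le d$, and so $t_N\le n/2$.

For the upper bound, take $t=t_N+1+m$. If $t\le2n/3$, then (13) gives $NV_t\ge b^mNV_{t_N+1}>b^md^2$, and Theorem 4.2 yields $R(N)\le t+C$. If $t>2n/3$, then $n<6(m+1)$, and (2) gives $R(N)\le n<6(m+1)$.

For the lower bound, take $t=t_N-m$, which we may assume is nonnegative. Put

$$
r=\Big\lceil\frac{Nn^2\log d}{cd}\Big\rceil\le\frac{2Nn^2\log d}{cd}\le\frac{b^mN}d.
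$$

By (13), $rV_t\le NV_{t_N}/d\le d$. Theorem 4.3(a) applies and gives $R(N)\ge R(N,r)\ge t_N-m-4$. $\square$

*Proof of the Corollary.* For $t\le n/2$, the usual bounds on Hamming balls read

$$
\frac{e^{nH(t/n)}}{n+1}\le V_t\le e^{nH(t/n)}.
$$

If $|t-\varepsilon n|\le6$, then $nH(t/n)=nH(\varepsilon)+O(1)$, with a constant depending only on $q$ and $\varepsilon$.

For the upper bound, apply Theorem 4.2 with $t=\lfloor\varepsilon n\rfloor-1$. It shows that $\lceil(Cn\log d)^4d^2/V_t\rceil$ copies suffice at every rank. In addition, O'Donnell and Wright (2016) give an estimator with $\mathbb E\|\widehat\rho-\rho\|_1\le C\sqrt{rd/N}$ on $\mathcal S_r$. By (2), $O(rd/\varepsilon^2)$ copies also suffice. The smaller of these two numbers is at most $n^Cdr_\varepsilon$ for large $n$.

For the lower bounds, take $t=\lceil\varepsilon n\rceil+5$. Since $H(\varepsilon)<\log q$, we have $V_t\le d$ for large $n$. Then $r'=\min\{r,\lfloor d/V_t\rfloor\}$ is a positive integer, and $r'/r_\varepsilon$ is bounded below by a positive constant depending only on $q$ and $\varepsilon$. We have $r'V_t\le d$, $\mathcal S_{r'}\subset\mathcal S_r$ and $t-4>\varepsilon n$. Parts (a) and (b) of Theorem 4.3, applied at rank $r'$, give the two claims. $\square$
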